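# When the Best Equilibrium Is No Better: The Exact Price of Stability of Weighted Congestion Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** The price of stability (PoS) compares the best Nash equilibrium of a game with the system optimum. For weighted congestion games with polynomial costs of degree $d$, its value has not been known for any $d\ge1$. The best bounds differ by a factor exponential in $d$, and for affine costs they leave the interval $[1.577,\,2]$. We determine the value for every degree. It is $2$ for $d=1$. For $d\ge2$ it is $\Phi_d^{d+1}$, where $\Phi_d$ is the positive root of $x^{d+1}=(x+1)^d$, and so it equals the price of anarchy. More generally, the two prices coincide as soon as one admissible cost function is continuous, strictly increasing, unbounded and not affine. In that case our games have a single Nash equilibrium, even among mixed strategies. The proofs take a game with a bad equilibrium, and then remove its good equilibria with incentives that are supplied by additional users at negligible system cost.

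## 1 Introduction

Users of a shared network rarely impose equal loads on it, and weighted congestion games are the standard model for this situation. The cost of their *worst* equilibrium, measured by the price of anarchy, is well understood. A system operator who can recommend an allocation is more interested in the *best* equilibrium, since this is the cheapest recommendation that users will follow. The corresponding metric is the price of stability.

This paper determines how much such a recommendation can achieve in the worst case. We first describe the two settings in which the question has been studied most.

### 1.1 Motivating example #1: Polynomial costs

Suppose that resource costs are polynomials of degree at most $d$ with nonnegative coefficients. The price of anarchy is then $\Phi_d^{d+1}$, where $\Phi_d\sim d/\ln d$ is the positive root of $x^{d+1}=(x+1)^d$ [1]. When all weights are equal, selecting the equilibrium helps a great deal, because the price of stability is only $\Theta(d)$ [10].

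For general weights, Christodoulou, Gairing, Giannakopoulos and Spirakis [12] proved a lower bound of $(\beta_d\Phi_d)^{d+1}$ for $d\ge9$, where $\beta_d\to1/2$. This leaves a gap of roughly $2^d$.

**– Characterization:** Does the best equilibrium have a better worst case guarantee than the worst one?

### 1.2 Motivating example #2: Affine costs

With affine costs the game has a potential function [14], whose minimizer is an equilibrium that costs at most twice the optimum (see, e.g., [6]). Selection therefore does help here, as the price of anarchy is $\Phi_1^2\approx2.618$ [4]. To our knowledge, the best lower bound is still $1+1/\sqrt3\approx1.577$, the exact value for equal weights [8, 13].

**– Characterization:** Is there always an equilibrium that improves on the factor $2$ by a fixed amount?

### 1.3 Our contributions

The answer to both questions is no.

1. We prove that the price of stability equals the price of anarchy for every class of weighted congestion games that admits a continuous, strictly increasing, unbounded and non-affine cost function (Theorem 1). The games we construct have a unique Nash equilibrium, pure or mixed.
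2. We prove that the price of stability for affine costs is exactly $2$ (Theorem 2).
3. We deduce the exact value $\Phi_d^{d+1}$ for polynomials of every degree $d\ge2$, for both pure and mixed equilibria (Corollary 1).

### 1.4 Related literature

Chandan, Paccagnan and Marden [9] study the price of anarchy of unweighted games. They classify resources by their use in two allocations, impose one linear inequality per type, and assemble a worst case game from the types whose inequalities bind. They also treat the costs that users perceive as design variables, separate from the system cost. Section 2.2 states the upper bounds in a similar linear programming form. For the lower bounds, we design incentives that destroy every equilibrium but one. Our model contains no external incentives, so the main task is to generate them inside the game.

The linear programming view also appears in [6]. The upper bounds that we match are known [1, 6], and we rederive them to identify the binding types. Our base games are variants of familiar lower bounds with geometric weights [1, 4, 5, 8]. The price of stability was popularized in [2], and the cost of potential minimizers in unweighted games is studied in [3]. For approximate equilibria of weighted games, much smaller bounds are available [7, 12, 15].

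Affine and exponential costs play a special role in our proof, as they do in the characterizations of potentials and of pure equilibria in [16, 17]. Auxiliary users who pass bits through shared resources, or who control the moves of others, appear in the hardness proofs of [11, 18]. Section 3.3 explains how our construction differs.

### 1.5 Outline

Section 2 presents the model, the upper bounds, the base games and our basic gadget. Section 3 treats non-affine costs and Section 4 treats affine costs. Section 5 gives examples, and Section 6 concludes.

## 2 Resource Types in Weighted Congestion Games

### 2.1 Weighted congestion games

A game has finitely many users and a finite set $\mathcal R$ of resources. User $i$ has a weight $w_i>0$ and an action set $\mathcal A_i\subseteq2^{\mathcal R}$. In an allocation $a$, the load $x_r(a)$ is the total weight of the users of resource $r$. The user costs and the system cost are
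$$J_i(a)=w_i\sum_{r\in a_i}c_r(x_r(a)),\qquad C(a)=\sum_iJ_i(a)=\sum_rx_r(a)\,c_r(x_r(a)).$$
The factor $w_i$ in $J_i$ does not affect the equilibria. Unused resources contribute zero.

A *basis* $\mathcal B$ is a set of nondecreasing functions $(0,\infty)\to[0,\infty)$. The class $\mathcal G(\mathcal B)$ consists of the games with $\min_aC(a)>0$ in which every $c_r$ is a nonnegative combination of members of $\mathcal B$. Writing $\mathrm{NE}(G)$ for the set of pure Nash equilibria of $G$, we define
$$\mathrm{PoS}(G)=\frac{\min_{a\in\mathrm{NE}(G)}C(a)}{\min_aC(a)},\qquad\mathrm{PoA}(G)=\frac{\max_{a\in\mathrm{NE}(G)}C(a)}{\min_aC(a)}.$$
The values $\mathrm{PoS}(\mathcal B)\le\mathrm{PoA}(\mathcal B)$ are the suprema over the games in $\mathcal G(\mathcal B)$ that have a pure equilibrium.

**Definition 1.** A cost function is *regular* if it is continuous, strictly increasing and unbounded.

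For an affine function $c(x)=Ax+A'$ and a multiset $S$ of weights with total $x$, let
$$q(S)=\sum_{w\in S}w^2,\qquad\psi_c(S)=\tfrac A2\big(x^2+q(S)\big)+A'x .$$
Adding a weight $w$ to $S$ increases $\psi_c$ by $w\,c(x+w)$. In an affine game, let $\Psi(a)$ be the sum over all resources $r$ of $\psi_{c_r}$, evaluated at the weights of the users of $r$. A deviation by user $i$ changes $\Psi$ and $J_i$ by the same amount. Hence every minimizer of this *potential* is a pure equilibrium [14].

### 2.2 A linear program over resource types

Given an allocation $a$ and an optimum $a^{\rm opt}$, the *type* of a resource is the pair $(S,S')$ of multisets of weights that use it in $a$ and in $a^{\rm opt}$. We write $x$ and $y$ for their totals. In analogy with [9], we minimize $\rho$ over multipliers $\nu,\kappa\ge0$, subject to
$$x\,c(x)\le\rho\,y\,c(y)+\nu\Big[x\,c(x)-\sum_{w\in S'}w\,c(x+w)\Big]+\kappa\big[\psi_c(S)-\psi_c(S')\big]\tag{1}$$
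for all $c\in\mathcal B$ and all types. The last term is present only if all members of $\mathcal B$ are affine.

**Proposition 1** (cf. [1, 6]). *The following statements hold.*

*(i) Let $d>0$ be real and $\mathcal B\subseteq\{x^p:0\le p\le d\}$. Every mixed Nash equilibrium has expected cost at most $\Phi_d^{d+1}C(a^{\rm opt})$.*

*(ii) If all members of $\mathcal B$ are affine, then $\mathrm{PoS}(\mathcal B)\le2$.*

*Proof.* Sum (1) over the resources, using their basis coefficients. The first bracket sums to at most $\sum_i[J_i(a)-J_i(a_i^{\rm opt},a_{-i})]$, which has nonpositive expectation at any Nash equilibrium. The second sums to $\Psi(a)-\Psi(a^{\rm opt})$, which is nonpositive when $a$ minimizes $\Psi$. It therefore suffices to exhibit feasible points, with $\kappa=0$ in case (i).

For (i), let $g_p(t)=(1+t^{1/(p+1)})^p$. This is nondecreasing in $p$. The claim is immediate for $t\le1$, and for $t\ge1$ it follows from $g_p(t)=t^{p/(p+1)}(1+t^{-1/(p+1)})^p$.

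With $u=t^{1/(d+1)}$ we have $g_d'(t)=\frac d{d+1}(1+u)^{d-1}u^{-d}$. This decreases in $u$, so $g_d$ is concave. At $\rho=\Phi_d^{d+1}$ we have $g_d(\rho)=\rho$ and $\mu:=g_d'(\rho)=\frac d{d+1}\cdot\frac{\Phi_d}{1+\Phi_d}<1$. Thus $g_p(t)\le(1-\mu)\rho+\mu t$. Taking $t=(x/y)^{p+1}$ gives
$$\sum_{w\in S'}w(x+w)^p\le y(x+y)^p\le(1-\mu)\rho\,y^{p+1}+\mu\,x^{p+1},$$
which also holds when $y=0$. This is (1) with $\nu=1/(1-\mu)$ and $\kappa=0$.

For (ii), take $(\rho,\nu,\kappa)=(2,0,2)$. The slack in (1) equals $q(S)+y^2-q(S')\ge0$ for $c(x)=x$, and it equals $x\ge0$ for $c(x)=1$. ∎

### 2.3 Games that realize the binding types

A game that matches one of these bounds should consist of types for which (1) binds and the relevant bracket vanishes. In case (i), this happens when $S'$ is a single user and $x=\Phi_d\,y$. In case (ii), it happens in the limit when $S'$ is a single user, $S$ consists of many small users, and $x=\sqrt2\,y$. One family of games realizes both.

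**Definition 2** (Layered game). Fix $d,\alpha>0$ and integers $k,L\ge1$, and put $H=4+\alpha^{d+1}$. Each layer $\ell=0,\dots,L$ contains $k$ users of weight $w_\ell=(k/\alpha)^\ell$. Every user has its own *home* resource, with cost $Hx^d$ in layer $0$ and cost $x^d/w_\ell^{d+1}$ in layer $\ell\ge1$. Every user has two actions:

- Action $1$ consists of the user's home.
- Action $0$ consists of all $k$ homes of the next layer. In layer $L$, it is instead a resource of cost zero.

We write $\mathbf 0$ and $\mathbf 1$ for the allocations in which everyone plays $0$ and $1$, respectively.

**Proposition 2.** *In the layered game, $C(\mathbf 0)/C(\mathbf 1)=\alpha^{d+1}L/(L+H)$. Moreover:*

*(i) If $\alpha<\Phi_d$, then $\mathbf 0$ is a Nash equilibrium.*

*(ii) If $d=1$ and $\alpha^2(1+1/k)<2$, then $\mathbf 0$ is the unique minimizer of $\Psi$.*

*Proof.* In $\mathbf 0$, each home in a layer $\ell\ge1$ has load $kw_{\ell-1}=\alpha w_\ell$. Users in layers below $L$ therefore pay $\alpha^{d+1}$ each, and users in layer $L$ pay nothing. In $\mathbf 1$, users in layer $0$ pay $H$ and all others pay $1$. This gives the ratio.

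A user who deviates from $\mathbf 0$ pays $H$ in layer $0$ and $(1+\alpha)^d$ in any other layer. Both exceed $\alpha^{d+1}$ when $\alpha<\Phi_d$, which proves (i).

For (ii), let $t_\ell$ be the fraction of layer $\ell$ that plays $1$ in an allocation $a$. Summing over the homes gives
$$\frac{\Psi(a)}k=Ht_0+\sum_{\ell=1}^L\Big[t_\ell+\alpha t_\ell(1-t_{\ell-1})+\frac{\alpha^2}2(1-t_{\ell-1})^2+\frac{\alpha^2}{2k}(1-t_{\ell-1})\Big].$$
Subtract the value at $\mathbf 0$, apply $t_\ell t_{\ell-1}\le(t_\ell^2+t_{\ell-1}^2)/2$, and collect the terms of each layer. Since $t_\ell^2\le t_\ell$ and $\alpha<2$, a layer $0<\ell<L$ contributes
$$\Big(1+\alpha-\alpha^2-\frac{\alpha^2}{2k}\Big)t_\ell-\Big(\alpha-\frac{\alpha^2}2\Big)t_\ell^2\ \ge\ \Big(1-\frac{\alpha^2}2-\frac{\alpha^2}{2k}\Big)t_\ell .$$
Layer $L$ contributes $(1+\alpha)t_L-\alpha t_L^2/2\ge t_L$. Layer $0$ contributes at least $(H-\alpha^2-\frac{\alpha^2}{2k}-\frac\alpha2)t_0\ge t_0$. All these coefficients are positive, so $\Psi(a)>\Psi(\mathbf 0)$ whenever $a\ne\mathbf 0$. ∎

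Proposition 2 does not yet bound the price of stability, because it does not exclude cheap equilibria. We now introduce the tools that will remove them.

### 2.4 Incentives generated inside the game

Fix a regular $c\in\mathcal B$, and note that $c>0$ on $(0,\infty)$. A *private charge* adds a chosen nonnegative constant to the cost of one action. It is realized by a resource that appears in this action alone and whose cost is a multiple of $c$. We give every action such a resource, possibly of cost zero, so that distinct actions are distinct sets.

**Definition 3** (Link). Let $i$ and $j$ be users of weights $u$ and $v$. A *link from $i$ to $j$* is a new resource of cost $\beta c$, with $\beta>0$, that is added to specified actions of $i$ and of $j$. It has a *background load* $z\ge0$. If $z>0$, this load is a new user of weight $z$ whose only action is this resource. The link *collides* when both $i$ and $j$ use it.

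*– Observation #1:* Whenever $j$ uses the link, it pays the *baseline* $\beta v\,c(z+v)$, and $i$ likewise pays $\beta u\,c(z+u)$. A collision costs $j$ the further amount
$$f=\beta v\,[c(z+u+v)-c(z+v)].$$
We call $f$ the *strength* of the link. Any positive strength can be obtained by choosing $\beta$. The same collision costs $i$ the further amount $R_z(u,v)f$, called the *recoil*, where
$$R_z(u,v)=\frac{u\,[c(z+u+v)-c(z+u)]}{v\,[c(z+u+v)-c(z+v)]}=\frac1{R_z(v,u)}.$$

*– Observation #2:* The baseline of an action is the sum of the baselines of its links. Once all links are installed, we *level* each user, using private charges to raise the baseline of each of its actions to the largest one. After leveling, links influence decisions only through collisions.

*– Observation #3:* The two baselines, the two collision costs and the cost of the background user add up to at most $\beta(z+u+v)\,c(z+u+v)$. We call this the *price* of the link. For fixed $u,v,z$, it is proportional to the strength.

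## 3 The Price of Stability for Non-Affine Costs

### 3.1 Stability equals anarchy

**Theorem 1.** *Suppose that $\mathcal B$ contains a regular function that is not affine. For every $\rho<\mathrm{PoA}(\mathcal B)$, there is a game in $\mathcal G(\mathcal B)$ that has exactly one mixed Nash equilibrium, and this equilibrium is pure and costs more than $\rho$ times the optimum. In particular,*
$$\mathrm{PoS}(\mathcal B)=\mathrm{PoA}(\mathcal B).$$

The theorem converts any lower bound on the price of anarchy into a lower bound on the price of stability. Uniqueness among mixed strategies matters because these classes contain games without pure equilibria. It shows that the bound does not come from ignoring a good mixed equilibrium.

### 3.2 Proof of Theorem 1

We first give an informal plan.

*– Step 1:* We handle exponential costs directly. For all other costs, we find two kinds of links whose recoil ratios have product less than one. Alternating them lets a weak incentive dictate a strong one.

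*– Step 2:* We take $N$ copies of a game with a bad equilibrium. A *monitor* locates the first copy that is not at this equilibrium. About $\log_2N$ *wires* amplify the address of that copy, and an *enforcer* goes there and penalizes all deviations.

*– Step 3:* We show that the enforcer must be idle in every equilibrium, so all copies are at the bad equilibrium.

*– Step 4:* We show that the added users cost only $O(\log N)$.

*Proof of Theorem 1.* Let $c\in\mathcal B$ be regular and not affine.

***– Step 1.*** Suppose first that $c(x)=Ae^{\phi x}+A'$. Regularity forces $A,\phi>0$. Consider a resource of cost $c(x)/c(W+w)$ and a user of weight $W$ who must use it. A second user, of weight $w$, either joins it and pays $w$, or pays a private charge of $2w$. Joining is strictly dominant, so the unique equilibrium costs $W+w$. The other allocation costs $2w+Wc(W)/c(W+w)$. As $W\to\infty$, the ratio tends to $e^{\phi w}$, which is arbitrarily large for large $w$. The theorem follows in this case.

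Now suppose that $c$ is neither affine nor of this form. We claim that there are $h>0$ and $z,z'\ge0$ with
$$R_z(h,2h)\,R_{z'}(2h,h)<1.\tag{2}$$
Since $R_{z'}(2h,h)=1/R_{z'}(h,2h)$, the claim can fail only if, for each $h$,
$$R_z(h,2h)=\frac12\Big(1+\frac{c(z+2h)-c(z+h)}{c(z+3h)-c(z+2h)}\Big)$$
is independent of $z$. The increments $c((j+1)h)-c(jh)$, for $j\ge1$, then form a geometric progression. So $c$ agrees on $\{h,2h,\dots\}$ with a strictly increasing function of the form $Ax+A'$ or $Ae^{\phi x}+A'$. Such a function is determined by its values at $1,2,3$, so it is the same function for all $h=1,\frac12,\frac14,\dots$. By continuity it equals $c$, a contradiction. This proves (2).

***– Step 2.*** Choose a game in $\mathcal G(\mathcal B)$ with a pure equilibrium $a^{\rm ne}$ and an optimum $a^{\rm opt}$ whose costs satisfy $C^{\rm ne}>\rho\,C^{\rm opt}$. Choose $\varepsilon>0$ with $C^{\rm ne}>\rho\,(C^{\rm opt}+2\varepsilon)$, and let $n$ be the number of users.

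Give user $i$ just two actions. Action $0$ is $a_i^{\rm ne}$, and action $1$ is $a_i^{\rm opt}$ with a private charge of $\varepsilon/n$. In the resulting game $G$, the allocation $\mathbf 0$ is a strict equilibrium of cost $C^{\rm ne}$, and $\mathbf 1$ costs $C^{\rm opt}+\varepsilon$.

Let $\Gamma$ exceed every user cost in $G$. By strictness, there is a $\delta>0$ with the following property: in any mixed profile of $G$ in which the expected number of users playing $1$ is below $\delta$, every user strictly prefers $0$.

For an integer $B\ge1$, take $N=2^B-1$ disjoint copies of $G$. Label the numbers $1,\dots,N+1$ with distinct strings of $B$ bits. We add the following users.

*The enforcer.* This user has weight $W$ and actions $1,\dots,N+1$. For each $m\le N$ and each user $i$ of copy $m$, a link from the enforcer to $i$ joins the enforcer's action $m$ with action $1$ of $i$. It has strength $\Gamma$ and no background load. The baseline of $i$ on this link is
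$$\frac{\Gamma\,c(w_i)}{c(w_i+W)-c(w_i)}.$$
As $c$ is unbounded, we can fix $W$ so that this is at most $\varepsilon/n$ for every $i$. Let $K$ be the sum of the recoils of the $n$ links to one copy. Neither $W$ nor $K$ depends on $B$.

*The monitor.* This user has weight $h$ and actions $1,\dots,N+1$. For each $m\le N$ and each user $i$ of copy $m$, one link from $i$ to the monitor joins action $1$ of $i$ with all monitor actions greater than $m$. These links have no background load and a common strength $\sigma>0$, chosen so that their prices sum to at most $1$. Let $\eta=\sigma\delta/(N+2)$. The monitor's action $m$ carries a private charge of $(N+1-m)\eta$, in addition to leveling.

*The wires.* For each of the $B$ bit positions there is a wire of new users $v_1,\dots,v_T$, where the even number $T$ is chosen below. User $v_j$ has actions $0$ and $1$. Its weight is $2h$ for odd $j$ and $h$ for even $j$.

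Let $v_0$ denote the monitor and $v_{T+1}$ the enforcer. The *bit* of a wire user is its action. The bit of $v_0$ or $v_{T+1}$ is the bit of its action's label in this wire's position.

For $j=1,\dots,T+1$, we install two links of strength $f_j$ from $v_{j-1}$ to $v_j$, one for each $b\in\{0,1\}$. Link $b$ joins the actions of $v_{j-1}$ that have bit $b$ with the actions of $v_j$ that have bit $1-b$. Exactly one of the two links collides if the bits differ, and neither collides otherwise. The background load is $z$ for odd $j\le T$, it is $z'$ for even $j$, and it is $0$ for $j=T+1$.

Let $R_j$ be the recoil ratio of these links. For $j\le T$, it alternates between the two factors in (2), and $R_{T+1}=R_0(h,W)$. Fix $\gamma>1$ such that $\lambda:=\gamma^2R_z(h,2h)R_{z'}(2h,h)<1$, and set
$$f_{T+1}=K+1,\qquad f_j=\gamma R_{j+1}f_{j+1}\quad(1\le j\le T).\tag{3}$$
The values $f_{T+1},f_T,f_{T-1}$ do not depend on $B$ or $T$, and $f_j=\lambda f_{j+2}$ for $j\le T-2$. Hence $\sum_jf_j$ is bounded independently of $B$ and $T$, and $f_1\to0$ as $T\to\infty$. Choose $T$ so large that
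$$B\,R_1f_1<\eta.\tag{4}$$
Finally, level all users. The resulting game $G_B$ belongs to $\mathcal G(\mathcal B)$.

***– Step 3.*** Consider any mixed Nash equilibrium of $G_B$. Let $P_m$ be the expected number of users in copy $m$ who play $1$.

Users in the copies suffer collisions only on action $1$. If $P_m<\delta$, every user of copy $m$ therefore strictly prefers $0$. Thus, for every $m$, either $P_m=0$ or $P_m\ge\delta$. Let $m^*$ be the smallest $m$ with $P_m\ge\delta$, or $m^*=N+1$ if there is none.

*The monitor plays $m^*$ with probability one.* Apart from the leveled baseline, its expected cost for action $m$ is
$$\sigma\sum_{m'<m}P_{m'}+(N+1-m)\eta+e_m,$$
where the expected recoil $e_m$ from the wires lies in $[0,\eta)$ by (4). An action $m<m^*$ costs $(m^*-m)\eta+e_m-e_{m^*}>0$ more than $m^*$. An action $m>m^*$ costs at least $\sigma\delta-N\eta-\eta=\eta>0$ more than $m^*$.

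*Every wire user plays the corresponding bit of $m^*$ with probability one.* Suppose this holds for $v_{j-1}$, where $1\le j\le T$. If $v_j$ plays the opposite bit, its collision costs are at least $f_j$. If it plays the same bit, they are at most $R_{j+1}f_{j+1}$, whatever $v_{j+1}$ does. By (3), the second amount is strictly smaller. The claim follows by induction on $j$.

*The enforcer plays $m^*$ with probability one.* Its collision costs for $m^*$ are at most $K$. Any other action disagrees with some wire and has collision costs of at least $K+1$.

If $m^*\le N$, then each user of copy $m^*$ pays an extra $\Gamma$ for action $1$ and strictly prefers $0$. This contradicts $P_{m^*}\ge\delta$. Hence $m^*=N+1$, every copy plays $\mathbf 0$, and the actions of all other users are determined. A mixed equilibrium exists by Nash's theorem, so this pure allocation is the only one. Its cost is at least $NC^{\rm ne}$.

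***– Step 4.*** Let every copy play $\mathbf 1$, while the added users keep their equilibrium actions. We bound the cost of this allocation by treating the groups of links separately. This is valid because a leveled baseline is at most the sum, over the groups, of the user's largest action baseline within each group.

- The resources of the copies contribute $N(C^{\rm opt}+\varepsilon)$.
- The links from the enforcer to the copies do not collide. They contribute at most $N\varepsilon$ to the baselines of the users in the copies. Each enforcer action contains the links of at most one copy, so they contribute a constant to the enforcer's baseline.
- The links from the copies to the monitor contribute at most $1$. The monitor's additional charge on action $N+1$ is zero.
- Each wire contributes at most the sum of the prices of its links. By Observation #3 and the bound on $\sum_jf_j$, this is at most a constant.

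The constants are independent of $B$. Consequently,
$$\mathrm{PoS}(G_B)\ge\frac{NC^{\rm ne}}{N(C^{\rm opt}+2\varepsilon)+O(B)},$$
which exceeds $\rho$ for large $B$. ∎

### 3.3 Comparison to existing literature

The lower bound of [12] tunes the instance itself until its bad equilibrium is unique, at the price of the factor $\beta_d^{d+1}$. We leave the instance essentially unchanged and obtain uniqueness from users who are shared among many copies. The bound of [12] has two features that ours lacks: it also holds for correlated equilibria, and it extends to network games.

In the circuit gadgets of [11, 18], costs decrease in the direction in which the circuit is evaluated, so that a gate cannot disturb its inputs. Our wires must do the opposite, because the monitor has to be cheap and the enforcer has to be powerful. Inequality (2) makes this possible. For affine costs every recoil ratio equals one, and Proposition 1(ii) shows that Theorem 1 then fails.

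## 4 The Price of Stability for Affine Costs

In an affine game, no added user can eliminate the minimizer of the potential. We show that a single added user can eliminate every other pure equilibrium.

**Theorem 2.** *If all members of $\mathcal B$ are affine and at least one is not constant, then $\mathrm{PoS}(\mathcal B)=2$. The supremum is approached by games with a unique pure Nash equilibrium.*

The proof has three steps.

*– Step 1:* We take $N$ copies of the layered game and add a *guide*, whose actions lead any copy to the potential minimizer one user at a time.

*– Step 2:* We show that this process cannot stop early.

*– Step 3:* We show that the guide's cost is negligible, and we pass to a general affine basis.

*Proof of Theorem 2.* Proposition 1(ii) gives the upper bound. For the lower bound we first use only multiples of $c(x)=x$. The recoil of every link then equals its strength.

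***– Step 1.*** Fix $\rho<2$. By Proposition 2(ii), with $\alpha$ close to $\sqrt2$ and $k,L$ large, there is a layered game $G$ whose potential $\Psi$ has the unique minimizer $\mathbf 0$ and which satisfies $C(\mathbf 0)>\rho\,(C(\mathbf 1)+\varepsilon)$ for some $\varepsilon>0$.

Identify the allocations of $G$ with $\{0,1\}^n$, and put $\Delta(s)=\Psi(s)-\Psi(\mathbf 0)$. Choose $\eta,M>0$ such that
$$2n\eta<\Delta(s)<M\qquad\text{for all }s\ne\mathbf 0.$$

For $s\ne\mathbf 0$, let $|s|$ be its number of ones and let $j=j(s)$ be the position of its first one. Let $s^-$ be obtained from $s$ by changing that position to zero. For $t\in\{0,1\}^n$, define the incentive
$$\tau_s(t)=M\cdot\big|\{i\ne j:t_i\ne s_i\}\big|+\theta_s(t_j),$$
where
$$\theta_s(1)=2|s|\eta-\Delta(s),\qquad\theta_s(0)=(2|s|-1)\eta-\Delta(s^-).$$
Both values of $\theta_s$ exceed $-M$. By construction,
$$\Delta(s)+\tau_s(s)=2|s|\eta,\qquad\Delta(s^-)+\tau_s(s^-)=(2|s|-1)\eta.\tag{5}$$

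Take $N$ disjoint copies of $G$ and add a guide of weight $W$. The guide has an *idle* action, and an action $(m,s)$ for each copy $m$ and each $s\ne\mathbf 0$. Action $(m,s)$ has its own links from the guide to the users of copy $m$, all without background load:

- for each $i\ne j(s)$, a link of strength $M$ to action $1-s_i$ of user $i$;
- for each $b\in\{0,1\}$, a link of strength $M+\theta_s(b)$ to action $b$ of user $j(s)$.

Level all users, and then add a private charge of $M$ to the idle action. Call this game $G_N$. It has the following two properties.

(a) Up to a common additive constant, the guide pays $0$ when idle, and it pays $\tau_s(t)$ for action $(m,s)$ when copy $m$ plays $t$.

(b) While the guide plays $(m,s)$, a deviation within copy $m$ changes the deviator's cost by the change in $\Delta+\tau_s$.

***– Step 2.*** Consider a pure equilibrium of $G_N$. Suppose that the guide plays $(m,s)$ and copy $m$ plays $t$.

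If $t_i\ne s_i$ for some $i\ne j(s)$, then a switch by user $i$ lowers $\tau_s$ by $M$ and raises $\Delta$ by less than $M$. By (b), this switch is profitable. Hence $t\in\{s,s^-\}$. If $t=s$, then user $j(s)$ gains $\eta$ by switching, by (5). Hence $t=s^-$.

The guide now has a profitable deviation, by (a) and (5). If $s^-=\mathbf 0$, then $\tau_s(s^-)=\eta>0$, and the guide prefers to be idle. Otherwise,
$$\tau_{s^-}(s^-)=(2|s|-2)\eta-\Delta(s^-)=\tau_s(s^-)-\eta,$$
and the guide prefers $(m,s^-)$. Both cases contradict equilibrium, so the guide is idle.

If some copy $m$ plays $s\ne\mathbf 0$, then $\tau_s(s)=2|s|\eta-\Delta(s)<0$, and the guide prefers $(m,s)$ to being idle. Thus every copy plays $\mathbf 0$. Affine games have a pure equilibrium, so this allocation is the unique one. Its cost is at least $NC(\mathbf 0)$.

***– Step 3.*** On a link of strength $f$, user $i$ has baseline $fw_i/W$ and the guide has baseline $fW/w_i$. The links of one copy do not depend on $N$. We can therefore fix $W$, independently of $N$, so that the leveled baselines of the users in each copy sum to at most $\varepsilon$.

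Each guide action involves at most one copy, so the guide's cost when idle is a constant $K$ independent of $N$. Letting the guide be idle and every copy play $\mathbf 1$ gives
$$\mathrm{PoS}(G_N)\ge\frac{NC(\mathbf 0)}{N(C(\mathbf 1)+\varepsilon)+K},$$
which exceeds $\rho$ for large $N$.

Finally, let $Ax+A'\in\mathcal B$ with $A>0$. Multiply all weights in $G_N$ by $\Lambda$, and replace each cost $\beta x$ by $\beta(Ax+A')/(A\Lambda^2)$. As $\Lambda\to\infty$, all user costs converge to those of $G_N$. For large $\Lambda$, every strictly profitable deviation remains profitable and the cost ratio stays above $\rho$. The new game is affine, so the one remaining allocation is its unique pure equilibrium. ∎

## 5 Illustrative Examples

### 5.1 Polynomial congestion games

**Corollary 1.** *The price of stability of weighted congestion games with polynomial costs of degree at most $d$ and nonnegative coefficients is $2$ for $d=1$ and $\Phi_d^{d+1}$ for every $d\ge2$. For $d\ge2$, the value is the same if the best mixed Nash equilibrium replaces the best pure one.*

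*Proof.* The case $d=1$ is Theorem 2. For $d\ge2$, Proposition 2(i) with $\alpha\uparrow\Phi_d$ and $L\to\infty$ gives $\mathrm{PoA}\ge\Phi_d^{d+1}$. Theorem 1 transfers this bound to games with a unique mixed equilibrium, which is pure. Proposition 1(i) gives the matching upper bound. ∎

The table shows the first values. The second column is the lower bound inherited from unweighted games.

| $d$ | PoS, unweighted [8, 10, 13] | **PoS, weighted (Corollary 1)** | PoA, weighted [1, 4] |
|---|---|---|---|
| 1 | 1.58 | **2** | 2.618 |
| 2 | 2.36 | **9.909** | 9.909 |
| 3 | 3.32 | **47.82** | 47.82 |
| 4 | 4.40 | **277.0** | 277.0 |

### 5.2 Real exponents

The proof of Corollary 1 applies to the basis $\{x^d\}$ for every real $d>0$. The price of stability is $\Phi_d^{d+1}$ for $d\ne1$, and it is $2$ for $d=1$. It thus tends to $2.618\ldots$ as $d\to1$ from either side. In the worst case, an arbitrarily small change in the exponent removes the whole advantage of the best equilibrium.

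### 5.3 Three distinct weights

For $c(x)=x^2$, we have $R_0(1,2)=4/5$ and $R_1(2,1)=7/6$. Their product is $14/15$, so (2) holds with $h=1$, $z=0$ and $z'=1$. If the construction of Section 3 starts from an unweighted game, then all users except the enforcer have weight $1$ or $2$.

For every $d\ge2$, games with three distinct weights therefore have a price of stability at least as large as the unweighted price of anarchy. For $d=2,3,4$, these values are about $9.58$, $41.54$ and $267.6$ [1], already close to those for arbitrary weights.

## 6 Conclusions and Future Work

For weighted congestion games with regular costs, we have shown that there are exactly two possibilities. If all costs are affine, the price of stability is $2$. Otherwise it equals the price of anarchy. This gives the exact value for polynomial costs of every degree. In both cases, a base game supplies a bad equilibrium, and users shared among many copies remove the alternatives.

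Several related questions remain open. Theorem 1 uses the independence of mixed strategies and gives no bound for correlated equilibria. Theorem 2 concerns pure equilibria only. Our action sets are also unrestricted, so the exact values for network games and singleton games are still unknown.

## References

[1] S. Aland, D. Dumrauf, M. Gairing, B. Monien and F. Schoppmann. Exact price of anarchy for polynomial congestion games. *SIAM J. Comput.* 40 (2011).

[2] E. Anshelevich, A. Dasgupta, J. Kleinberg, É. Tardos, T. Wexler and T. Roughgarden. The price of stability for network design with fair cost allocation. *SIAM J. Comput.* 38 (2008).

[3] A. Asadpour and A. Saberi. On the inefficiency ratio of stable equilibria in congestion games. *WINE* 2009.

[4] B. Awerbuch, Y. Azar and A. Epstein. The price of routing unsplittable flow. *STOC* 2005.

[5] K. Bhawalkar, M. Gairing and T. Roughgarden. Weighted congestion games: the price of anarchy, universal worst-case examples, and tightness. *ACM Trans. Econ. Comput.* 2 (2014).

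[6] V. Bilò. A unifying tool for bounding the quality of non-cooperative solutions in weighted congestion games. *Theory Comput. Syst.* 62 (2018).

[7] I. Caragiannis and A. Fanelli. On approximate pure Nash equilibria in weighted congestion games with polynomial latencies. *ICALP* 2019.

[8] I. Caragiannis, M. Flammini, C. Kaklamanis, P. Kanellopoulos and L. Moscardelli. Tight bounds for selfish and greedy load balancing. *Algorithmica* 61 (2011).

[9] R. Chandan, D. Paccagnan and J. R. Marden. When smoothness is not enough: toward exact quantification and optimization of the price of anarchy. arXiv:1911.07823.

[10] G. Christodoulou and M. Gairing. Price of stability in polynomial congestion games. *ACM Trans. Econ. Comput.* 4 (2016).

[11] G. Christodoulou, M. Gairing, Y. Giannakopoulos, D. Poças and C. Waldmann. Existence and complexity of approximate equilibria in weighted congestion games. *Math. Oper. Res.* 48 (2023).

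[12] G. Christodoulou, M. Gairing, Y. Giannakopoulos and P. G. Spirakis. The price of stability of weighted congestion games. *SIAM J. Comput.* 48 (2019), 1544–1582.

[13] G. Christodoulou and E. Koutsoupias. On the price of anarchy and stability of correlated equilibria of linear congestion games. *ESA* 2005.

[14] D. Fotakis, S. Kontogiannis and P. Spirakis. Selfish unsplittable flows. *Theoret. Comput. Sci.* 348 (2005).

[15] Y. Giannakopoulos and D. Poças. A unifying approximate potential for weighted congestion games. arXiv:2005.10101.

[16] T. Harks and M. Klimm. On the existence of pure Nash equilibria in weighted congestion games. *Math. Oper. Res.* 37 (2012).

[17] T. Harks, M. Klimm and R. H. Möhring. Characterizing the existence of potential functions in weighted congestion games. *Theory Comput. Syst.* 49 (2011).

[18] A. Skopalik and B. Vöcking. Inapproximability of pure Nash equilibria. *STOC* 2008.
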